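\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{question}[theo]{Question}
\theoremstyle{definition}
\newtheorem{de}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{re}[theo]{Remark}
\newcommand{\bG}{\mathbf{G}}\newcommand{\bL}{\mathbf{L}}\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}\newcommand{\bV}{\mathbf{V}}\newcommand{\bS}{\mathbf{S}}
\newcommand{\bC}{\mathbf{C}}\newcommand{\bK}{\mathbf{K}}\newcommand{\bB}{\mathbf{B}}
\newcommand{\cD}{\mathcal{D}}\newcommand{\cE}{\mathcal{E}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}\newcommand{\RG}{R\Gamma}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Inf}{Inf}
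\DeclareMathOperator{\Br}{Br}\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Lie}{Lie}
\title{Feit's finiteness conjecture for sources of simple modules and simple Mackey functors.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $k$ be an algebraically closed field of characteristic $p$ and let $Q$ be a finite $p$-group. Feit conjectured that only finitely many $kQ$-modules are sources of simple modules of finite groups. We prove this conjecture for all finite groups and all primes, together with its analogue for simple Mackey functors. The vertex of a simple module in a block $b$ of $kG$ does not bound the order of the defect groups of $b$, but it bounds their sectional rank. The main step is a bound for the primitive idempotents of $(kGb)^Q$ which depends only on $p$, on $|Q|$ and on this rank. The same bound applies to the $p$-permutation modules which index the projective modules of the $p$-local Mackey algebra.
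\end{abstract}
\noindent{\it\footnotesize A.M.S. subject classification: 20C20, 20C33, 20C05, 16G10.}

\section{Introduction and preliminaries}
\subsection{Introduction}
Let $k$ be an algebraically closed field of characteristic $p>0$ and let $b$ be a block of a finite group algebra $kG$. Th\'evenaz and Webb \cite{tw} attach to $b$ a block $b^\mu$ of the $p$-local Mackey algebra. Its indecomposable projective modules correspond to the indecomposable $p$-permutation modules in $b$. In his study of equivalences between such blocks, Rognerud \cite{rog} shows that the Morita class of $b$ does not determine that of $b^\mu$. His example is a $3$-block of $SL_2(3)$ which is Morita equivalent to $kC_3$, but whose simple module has a source of dimension $2$. The Mackey algebra thus records how the modules of $b$ restrict to $p$-subgroups. For a simple module these restrictions are governed by the source, and the basic finiteness problem was raised by Feit in 1979 \cite{feit}.

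\begin{question}[Feit]\label{q}
Let $Q$ be a finite $p$-group. As $G$ runs through all finite groups containing $Q$, do the simple $kG$-modules with vertex $Q$ have only finitely many sources, up to isomorphism?
\end{question}

A positive answer is known as Feit's conjecture. Dade proved it for sources of bounded dimension \cite{dade}, Puig for $p$-solvable groups, and Danz and M\"uller for several families related to the symmetric groups (see \cite{dm}). The method of \cite{dm} is to bound the defect group in terms of the vertex, and then to use finiteness results for blocks with a given defect group. The first step fails in general. For $p=2$ and $q\equiv1\bmod 4$, the principal block of $PSL_2(q)$ has simple modules with vertex $C_2\times C_2$, however large its defect groups are \cite{erd}. So theorems on blocks of bounded defect, such as the recent proof of Donovan's conjecture \cite{oai}, do not settle Question \ref{q}. We settle it in full.

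\begin{theo}\label{main}
\begin{enumerate}
\item Feit's conjecture holds for every prime $p$ and every finite $p$-group.
\item For every finite group $J$, the simple Mackey functors over $k$ with vertex $J$, for all finite groups containing $J$, have only finitely many sources up to isomorphism.
\end{enumerate}
\end{theo}

The \emph{rank} of a block is the least $r$ such that every subgroup of a defect group can be generated by $r$ elements. The \emph{size} $|j|$ of an idempotent $j$ of a finite dimensional algebra $A$ is the number of terms in a primitive decomposition of $j$ in $A$. Equivalently $|j|=\sum_S\dim jS$, the sum being over the simple $A$-modules. Theorem \ref{main} is deduced from the following result, in which the order of the defect groups plays no role.

\begin{theo}\label{bound}
There is a function $f(p,n,r)$ with the following property. Let $Q$ be a $p$-group of order at most $n$ acting on a finite group $G$, and let $b$ be a $Q$-stable block of $kG$ of rank at most $r$. Then every primitive idempotent of $(kGb)^Q$ has size at most $f(p,n,r)$ in $kG$.
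\end{theo}

The proof uses the classification of finite simple groups. Sections \ref{basic} and \ref{red} reduce it to quasi-simple groups, along the lines of the reductions known for Donovan's conjecture (see \cite{duvel}). Section \ref{dim} treats reductive groups of bounded dimension. In general $Q$ normalizes no Borel subgroup, so we construct a variety whose $Q$-fixed points are Deligne--Lusztig varieties of the centralizer of $Q$. Section \ref{qs} treats groups of unbounded Lie rank. It uses the Jordan decomposition of Bonnaf\'e and Rouquier, and abacus moves of the kind introduced by Scopes and developed for classical groups in \cite{hk} and \cite{oai}. The number of moves is unbounded, so each one has to be $Q$-equivariant and to lose nothing in the estimate. Section \ref{end} contains the proof of Theorem \ref{main} and an application to the blocks $b^\mu$. No result of \cite{oai} is used.

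\paragraph{Notation:} We may assume that $k=\overline{\mathbb F}_p$. We denote by $\cO$ a large enough complete discrete valuation ring of characteristic $0$ with residue field $k$. Modules are finitely generated, and $M\mid N$ means that $M$ is isomorphic to a direct summand of $N$. As in \cite{rog}, the Brauer quotient of $M$ at $Q$ is written $M[Q]$. Algebraic groups are written in bold type and are defined over $\overline{\mathbb F}_\ell$, with $\ell\neq p$ unless otherwise stated. If $F$ is a Steinberg endomorphism of $\bG$, then $G=\bG^F$ and $\cL(g)=g^{-1}F(g)$. Cohomology has coefficients in $k$ unless others are shown. Outside Section \ref{dim}, \emph{bounded} means bounded by a function of $p$, $n$ and $r$. We use \cite{gls} for automorphisms and Schur multipliers of simple groups.

\section{Basic results on idempotents and sources.}\label{basic}
\subsection{Sizes of idempotents.}
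\begin{de}
If a $p$-group $Q$ acts on a finite dimensional $k$-algebra $A$, then $\nu_Q(A)$ is the largest size in $A$ of a primitive idempotent of $A^Q$. If $G\trianglelefteq H$ and $b$ is a block of $kG$, then $\nu_H(b)$ is the maximum of $\nu_Q(kGb)$ over the $p$-subgroups $Q\leq H$ of order at most $n$ which fix $b$. The supremum over all $H$ is $\nu(b)$.
\end{de}

Theorem \ref{bound} says that $\nu(b)$ is bounded if $b$ has rank at most $r$. The modules $kGj$, for $j$ primitive in $(kG)^Q$, are the indecomposable summands of $kG=\Ind_Q^{G\rtimes Q}k$. Such a $j$ is \emph{local} if $\Br_Q(j)\neq0$. By a theorem of Puig, every $j$ is the sum of the $Q$-conjugates of a local primitive idempotent of $(kG)^R$, for some $R\leq Q$ (\S23 of \cite{th}).

\begin{lemma}\label{elem}
\begin{enumerate}
\item The number $\nu_Q(A)$ does not increase when $A$ is replaced by a quotient $Q$-algebra, or by $eAe$ for an idempotent $e\in A^Q$.
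\item If $Q$ permutes orthogonal idempotents $c_i$ with sum $1$ and stabilizers $Q_i$, then $\nu_Q(A)\leq|Q|\max_i\nu_{Q_i}(c_iAc_i)$.
\item If $Q$ permutes the factors of $A=\bigotimes_iA_i$ with stabilizers $Q_i$, then $\nu_Q(A)\leq|Q|\prod_i\nu_{Q_i}(A_i)$. The factor $|Q|$ can be omitted if $Q_i=Q$ for all $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the Krull--Schmidt theorem, $\nu_Q(A)\leq m$ if and only if $1$ is a sum of orthogonal idempotents of $A^Q$ of size at most $m$. This gives the case of quotients. A primitive idempotent of $(eAe)^Q$ is primitive in $A^Q$ and has the same size in $A$. For (2) and (3), choose primitive decompositions for representatives of the orbits, transport them by $Q$, and take orbit sums of the resulting idempotents or of their tensor products.
\end{proof}

\subsection{Endo-permutation sources of finite order.}
Let $\cD(H)$ be the class of $kH$-modules all of whose indecomposable summands have an endo-permutation source of finite order in the Dade group. Membership can be tested on a Sylow $p$-subgroup. By the Mackey formulas, these classes are closed under sums, summands, tensor products, duality, restriction, inflation, induction and tensor induction. If $M\in\cD(H)$ is projective over $N\trianglelefteq H$, then the vertices of its summands meet $N$ trivially, so $k\otimes_{kN}M\in\cD(H/N)$.

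Dade groups are finitely generated \cite{puig90}. So there is a bound $c(n)$ for the dimensions of the indecomposable modules in $\cD(Q)$, where $Q$ is any $p$-group of order at most $n$. The simple modules of $p$-solvable groups belong to $\cD$, because they have endo-permutation sources (\S30 of \cite{th}) and are algebraic \cite{feit2}.

\begin{de}
Let $S_0$ be a simple $kN$-module. If a $p$-group $Q$ acts on $N$ and fixes $S_0$, then the action of $Q$ on $\End_k(S_0)$ comes from a unique $kQ$-module structure on $S_0$. We call $S_0$ \emph{$Q$-good} if this module is in $\cD(Q)$, and \emph{good} if this holds for every such $Q$.
\end{de}

If $b$ has defect zero and its simple module is $Q$-good, with $|Q|\leq n$, then $\nu_Q(kNb)\leq c(n)$. If $Q$ permutes the factors of a direct product and fixes a tensor product of good simple modules, then this product is $Q$-good, by tensor induction.

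\begin{lemma}\label{product}
Let $b=\bigotimes b_i$ be a block of rank at most $r$ of $N=\prod K_i$. Let $Q$ be a $p$-group of order at most $n$ which acts on $N$, permutes the $K_i$ and fixes $b$. Suppose that the $b_i$ of defect zero have good simple modules, and that $\nu(b_i)\leq m$ for the others, where $m\geq1$. Then $\nu_Q(kNb)\leq n\,c(n)\,m^r$.
\end{lemma}
\begin{proof}
At most $r$ of the $b_i$ have positive defect. Apply the remarks above to the product of the other ones, and use Lemma \ref{elem}(3).
\end{proof}

\begin{lemma}\label{clifford}
Let $N\trianglelefteq H$ with $H/N$ $p$-solvable, and let $S_0$ be a simple $kN$-module. All simple $kH$-modules over $S_0$ belong to $\cD(H)$ if and only if $S_0$ is $Q$-good for every $p$-subgroup $Q\leq H$ which fixes it.
\end{lemma}
\begin{proof}
The module $S_0$ extends to a module $\tilde S_0$ for a central $p'$-extension $\tilde I$ of its inertia group $I$, with kernel $Z$. The simple modules over $S_0$ are the $\Ind_I^H(\tilde S_0\otimes U)$, where $U$ is a simple module of the $p$-solvable group $\tilde I/N$ over a prescribed character of $Z$. The second condition says that $\tilde S_0\in\cD(\tilde I)$, so it implies the first.

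Conversely, induce the prescribed character from the product of $Z$ and a Sylow $p$-subgroup. The result has dimension prime to $p$, hence so does some $U$. For this $U$ we have $\tilde S_0\mid(\tilde S_0\otimes U)\otimes U^*$.
\end{proof}

Let $B$ and $B'$ be blocks of $kH$ and $kH'$ with a common defect group $D$, and with source algebras $A$ and $A'$. We call $B$ a \emph{twist} of $B'$ if $A\cong e(\End_k(V)\otimes A')e$ as $D$-algebras, for some $V\in\cD(D)$ and some $D$-fixed idempotent $e$. This relation is transitive. Every local primitive idempotent of $(kHB)^R$ can be conjugated, together with $R$, into $A$ and $D$. So Puig's theorem and Lemma \ref{elem} give
\begin{equation}\label{twist}
\nu_H(B)\leq n\,c(n)\,\nu_{H'}(B').
\end{equation}

\begin{theo}[K\"ulshammer--Puig]\label{kp}
Let $B$ be a block of $kH$ covering an $H$-stable nilpotent block of $N\trianglelefteq H$, whose simple module $S_0$ is $Q$-good for all $p$-subgroups $Q\leq H$. Then $B$ is a twist of a block of a group $H'$ which has a normal subgroup $N'\leq Z(H')O_p(H')$ with $H'/N'\cong H/N$.
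\end{theo}
\begin{proof}
This is the main theorem of \cite{kp}, with the twisted group algebra replaced by a central $p'$-extension. The endo-permutation module which occurs there is a direct summand of $S_0$, so it belongs to $\cD$.
\end{proof}

\subsection{Normal subgroups.}
\begin{lemma}\label{layer}
Let $N\leq G$ be normal subgroups of $H$, let $b$ be a block of $kN$ of rank at most $r$, and let $m$ be the maximum of $\nu_H(B)$ over the blocks $B$ of $kG$ covering $b$.
\begin{enumerate}
\item We have $m\leq n\,|G:N|\,\nu_H(b)$.
\item If $G/N$ is a $p$-group, a $p'$-group or an abelian group, then $m/\nu_H(b)$ and $\nu_H(b)/m$ are bounded.
\end{enumerate}
\end{lemma}
\begin{proof}
Induction and restriction between $N$ and $G$ split an indecomposable projective module into at most $|G:N|$ summands. With Lemma \ref{elem}(2) this gives (1).

Suppose that $G/N$ is a $p$-group. By Green's indecomposability theorem, applied to $N\leq G$ and to $N\rtimes Q\leq G\rtimes Q$, a primitive idempotent of $(kN)^Q$ stays primitive in $(kG)^Q$ and keeps its size. This proves (2) in that case, with no condition on the rank. The abelian case follows from the two others, by passing through the $p'$-part of $G/N$ first.

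Suppose that $G/N$ is a $p'$-group. Since $bkGb=kG_bb$, Lemma \ref{elem} allows us to assume that $b$ is $H$-stable, and it is enough to compare $\nu_Q(kNb)$ with $\nu_Q(kGb)$. Following Dade \cite{dade73}, let $G_0$ be the group of elements of $G$ which act on $kNb$ as inner automorphisms. Then $G/G_0$ embeds in the group of self-equivalences of $kNb$ with trivial source. By Theorem 1.1 and Remark 1.2 of \cite{bkl}, the latter is an extension of a section of $\Aut(D)$ by a subgroup of $\Hom(E,k^\times)$, where $D$ is a defect group and $E$ is the inertial quotient. Hence $|G:G_0|\leq|GL_r(p)|^2$. Since $kG_0b\mid kGb$ as $G_0\rtimes Q$-modules, the first remark of the proof shows that $\nu_Q(kG_0b)$ and $\nu_Q(kGb)$ differ by a factor of at most $|G:G_0|$.

The homogeneous units of the $G_0/N$-graded algebra $kG_0b$ which centralize $N$ form a central extension of $G_0/N$ by $Z(kNb)^\times$. This last group is the product of $k^\times$ and a $p$-group. So those units whose order divides $|G_0:N|$ generate a finite $Q$-stable $p'$-group which maps onto $G_0/N$. Its linear span $C$ has dimension $|G_0:N|$, and $kG_0b=kNb\otimes C$ as $Q$-algebras.

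Simple modules of $p'$-groups are good, so $\nu_Q(C)\leq n\,c(n)$. Since $p\nmid\dim C$, the algebra $C$ has a $Q$-stable block $\End_k(V)$ with $p\nmid\dim V$. Then $k\mid V\otimes V^*$, so $kNb\cong e(kG_0b\otimes C^{op})e$ for a $Q$-fixed idempotent $e$. By Lemma \ref{elem}, the numbers $\nu_Q(kNb)$ and $\nu_Q(kG_0b)$ differ by a factor of at most $n\,c(n)$.
\end{proof}

\section{Reduction to quasi-simple groups.}\label{red}
\begin{prop}\label{reduction}
Theorem \ref{bound} follows from the next two statements, in which $K$ runs through the universal covers of the non-abelian finite simple groups.
\begin{itemize}
\item[(a)] The simple module of a block of $kK$ with central defect group is good.
\item[(b)] For all $n$ and $r$, the number $\nu(b)$ is bounded on the blocks $b$ of $kK$ of rank at most $r$.
\end{itemize}
\end{prop}
\begin{proof}
Passing from $G$ to $G\rtimes Q$ increases the rank by at most $\log_pn$. So by Lemma \ref{layer} it is enough to bound $\nu_H(B)$ for a block $B$ of $kH$ of rank at most $r$. By \eqref{twist} and transitivity, we may assume that $B$ is not a twist of a block for which the index $|H:Z(H)O_p(H)|$ is smaller. The Fong--Reynolds correspondence preserves source algebras, and the relevant inertia groups contain $Z(H)O_p(H)$. So every block of a normal subgroup covered by $B$ is $H$-stable.

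Let $E_0$ be the product of those components of $H$ of order divisible by $p$ on which $B$ covers a block of central defect. Put $N=O_{p'}(H)O_p(H)E_0$. The block of $O_{p'}(H)E_0$ covered by $B$ has central defect, so the block of $N$ covered by $B$ is nilpotent. Its simple module is $Q$-good for every $p$-subgroup $Q\leq H$, by (a) and by Lemma \ref{clifford} for $E_0\trianglelefteq NQ$. Theorem \ref{kp} and minimality give $N=Z(H)O_p(H)$. Hence $E_0=1$ and $O_{p'}(H)\leq Z(H)$.

Let $E$ be the product of all the components $K_1,\dots,K_t$ of $H$, and let $b$ be the block of $E$ covered by $B$. The image in $E/Z(E)$ of a defect group of $b$ is a direct product of $t$ non-trivial groups, so $t\leq r$. The algebra $kEb$ is a quotient of a tensor product of $t$ blocks of universal covers, each of rank at most $r+2$, and automorphisms lift to these covers. So $\nu_H(b)$ is bounded, by (b) and Lemma \ref{elem}.

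Let $H_0$ be the kernel of the action of $H$ on the set of components and on the Frattini quotient of $O_p(H)$. Its index is bounded. The $p'$-elements of $C=C_{H_0}(E)$ centralize the generalized Fitting subgroup $Z(H)O_p(H)E$, so they are central in $H$. Moreover $H_0/EC$ embeds in $\prod_i\Out(K_i/Z(K_i))$, which has derived length at most $3$. So $E$ is joined to $H$ by a bounded number of normal subgroups of $H$, each successive quotient being a $p$-group, a $p'$-group or a group of bounded order. Lemma \ref{layer} completes the proof.
\end{proof}

\section{Reductive groups of bounded dimension.}\label{dim}
In this section $\bG$ is a connected reductive group with a Steinberg endomorphism $F$, and \emph{bounded} means bounded in terms of $p$, $n$ and $\dim\bG$. Let $q$ be the common absolute value of the eigenvalues of $F$ on the character group of an $F$-stable maximal torus. We have $|G|\leq(q+1)^{\dim\bG}$.

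\subsection{Deligne--Lusztig complexes.}
A bounded complex of modules is homotopy equivalent to a unique complex with no non-zero contractible summand. We call the indecomposable summands of the terms of this complex the \emph{pieces} of the given one. For a perfect complex $C$ of $kG$-modules, the pieces are those of a bounded complex of projectives representing it, and $\|C\|$ is their number. It is the total dimension of $\mathrm{Ext}^*(C,\bigoplus_SS)$, where $S$ runs through the simple modules, so it is subadditive on triangles.

If $\bL\bV$ is a parabolic subgroup with $F$-stable Levi complement $\bL$, put
\[Y_\bV=\{g\bV\in\bG/\bV\ ;\ \cL(g)\in\bV F(\bV)\}.\]
This variety is smooth, quasi-affine and of pure dimension $\dim\bV/(\bV\cap F(\bV))$. For a semisimple $p'$-element $s$ of the dual group, $e_s$ is the sum of the blocks which meet the Lusztig series $\cE(G,s)$. For an $F$-stable torus $\bT$ and $\theta:\bT^F\to k^\times$, the block of $\theta$ is $e_\theta$. We use the following results.
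\begin{itemize}
\item[(R1)] If a finite group $\Gamma$ acts on a quasi-projective variety $Y$, then $\RG_c(Y)$ is represented by a complex of $p$-permutation $k\Gamma$-modules in degrees $0,\dots,2\dim Y$, whose vertices fix points of $Y$. Its Brauer quotient at $R$ is homotopy equivalent to the corresponding complex of $Y^R$ \cite{rickard}.
\item[(R2)] Let $\bT\bU$ be a Borel subgroup with $\bT$ $F$-stable. Then $\RG_c(Y_\bU)e_\theta$ is perfect over $kG$ and belongs to $e_s$, where $s$ corresponds to $(\bT,\theta)$ (Th\'eor\`eme 9.3 of \cite{br}).
\item[(R3)] Every indecomposable projective $kG$-module is a piece of some $\RG_c(Y_\bU)$. If $\dim Y_\bU$ is minimal for this property, the module occurs only in degree $\dim Y_\bU$ (\S8 of \cite{br}). We call this minimal dimension the \emph{depth} of the module.
\item[(R4)] The character $\Phi$ of a non-zero projective module in $e_s$ has a constituent in $\cE(G,s)$.
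\end{itemize}
To see (R4), note that the regular character is uniform, so $\langle\Phi,R_\bT^\bG\eta\rangle\neq0$ for some $(\bT,\eta)$. This scalar product does not change when $\eta$ is replaced by its $p'$-part.

Estimates close to the next one are obtained in \cite{oai} from the tilting sheaves of Eteve \cite{eteve}. We give a direct proof.

\begin{prop}\label{dl}
\begin{enumerate}
\item The reduction modulo $p$ of an irreducible character of $G$ has bounded length.
\item If $q\geq11^{\dim\bG}$, then $\|\RG_c(Y_\bU)e_\theta\|$ is bounded, for all $\bT\bU$ and $\theta$ as in (R2).
\end{enumerate}
\end{prop}
\begin{proof}
We may assume that $q\geq11^{\dim\bG}$. Let $\mathbf w=(s_1,\dots,s_m)$ be a word in the simple reflections, with $m\leq\dim\bG$. Let $\overline X(\mathbf w)$ be the variety of sequences of Borel subgroups $\bB_0,\dots,\bB_m=F(\bB_0)$ such that $\bB_{i-1}$ and $\bB_i$ are equal or in relative position $s_i$. It is smooth and projective, and the divisors $D_i=\{\bB_{i-1}=\bB_i\}$ have normal crossings. The strata are the varieties $X(\mathbf v)$ of the subwords $\mathbf v\leq\mathbf w$. Let $\pi:Y(\mathbf w)\to X(\mathbf w)$ be the usual torsor under a finite torus $T_{\mathbf w}$. Every $Y_\bU$ is isomorphic to some $Y(\mathbf w)$.

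First, $X(\mathbf w)$ is affine, by the argument of \S9.7 of \cite{dl}. Indeed, let $\varpi$ be the average under $F/q$ of the half-sum of the positive roots. Then $11\varpi-s_i\varpi$ is strictly dominant. If $\mathcal M_i(\lambda)$ is the class of the line bundle of weight $\lambda$ pulled back along $\bB_i$, then $\langle\lambda,\alpha_i^\vee\rangle D_i$ has class $\mathcal M_i(\lambda)-\mathcal M_{i-1}(s_i\lambda)$. Taking $\lambda=11^{m-i}\varpi$ and summing over $i$, we obtain a positive combination of the $D_i$ which is ample. So the pieces of $\RG_c(Y(\mathbf w))$ lie in degrees $m,\dots,2m$, and those of $\RG(Y(\mathbf w))$ lie in degrees at most $m$.

Let $\iota$ be the inclusion of $X(\mathbf w)$ in $\overline X(\mathbf w)$. By Th\'eor\`eme 1.2 of \cite{br2}, the restriction of $\iota_*\pi_*k$ to a stratum $X(\mathbf v)$ of codimension $c$ is the direct image of $k$ from $Y(\mathbf v)/N_{\mathbf v}$, for a subgroup $N_{\mathbf v}\leq T_{\mathbf v}$. Since $\pi$ is tame, the restriction of $R^a\iota_*\pi_*k$ is a sum of $\binom ca$ copies of this sheaf. So the cone of $\RG_c(Y(\mathbf w))\to\RG(Y(\mathbf w))$ is an iterated extension of boundedly many complexes
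\[\RG_c(Y(\mathbf v))\otimes^L_{kN_{\mathbf v}}k\,[-a],\qquad\mathbf v<\mathbf w,\quad0\leq a\leq m.\]

For a simple module $S$, let $h^i_{\mathbf w}(S)=\dim H^i(S^*\otimes^L_{kG}\RG_c(Y(\mathbf w)))$. This is the multiplicity of the projective cover of $S$ among the pieces of degree $i$. The groups $N_{\mathbf v}$ are abelian of bounded rank. So the first $2m+1$ terms of a minimal projective resolution of $k$ over $kN_{\mathbf v}$ have boundedly many summands. The long exact sequence of the cone now gives a bounded $C$ such that
\[\sum_{i>m}h^i_{\mathbf w}(S)\leq C\sum_{\mathbf v<\mathbf w}\sum_ih^i_{\mathbf v}(S).\]
For $\chi\in\mathrm{Irr}(G)$, the numbers $h^i_{\mathbf w}(\chi)=\sum_Sd_{\chi S}\,h^i_{\mathbf w}(S)$ satisfy the same inequality. Their alternating sum is $\sum_\eta\langle\chi,R_{\mathbf w}(\eta)\rangle$, with $\eta\in\mathrm{Irr}(T_{\mathbf w})$. This has absolute value at most $|W|^2$, where $W$ is the Weyl group. By induction on $m$, all the $h^i_{\mathbf w}(\chi)$ are bounded.

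Now (1) follows from (R3). By (R2) and (R4), the number in (2) is at most $\sum_i\sum_{\chi\in\cE(G,s)}h^i_{\mathbf w}(\chi)$, and $|\cE(G,s)|\leq|W|^2$.
\end{proof}

\subsection{Actions of $p$-groups.}
If a $p$-group $R$ of order at most $n$ acts on $\bG$ by algebraic automorphisms, then $\bG^R$ is reductive and its group of components is a $p$-group of bounded order. This follows by induction on $|R|$ from Steinberg's results on a single semisimple automorphism (see \S1 of \cite{digne}).

\begin{theo}\label{smalldim}
If a $p$-group $Q$ of order at most $n$ acts on $\bG$ by algebraic automorphisms commuting with $F$, then $\nu_Q(kG)$ is bounded.
\end{theo}
\begin{proof}
We may assume that $q\geq11^{\dim\bG}$, that $Q\neq1$, and that the theorem holds for smaller $p$-groups. By Puig's theorem only local idempotents need to be considered.

Put $\hat G=G\rtimes Q$. Let $\mathcal P$ be the set of indecomposable $p$-permutation $k\hat G$-modules whose vertex is a complement of $G$. Every complement acts algebraically on $\bG$. So when we study a given $M\in\mathcal P$, we may call its vertex $Q$ and write $M=kGj$, with $j$ local and primitive in $(kG)^Q$.

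Let $\Sigma$ be the sum of the simple $k\hat G$-modules. Its restriction to $G$ contains each simple $kG$-module once. For a $k\hat G$-module $M$, let $M^\natural$ be the $k[\hat G/G]$-module $\Hom_G(M,\Sigma)$. If $M=kGj$, then $M^\natural=j\Sigma$ has dimension $|j|$.

\medskip\noindent$1.$ \emph{For $M\in\mathcal P$, we have $\dim M^\natural\leq n\dim\hat H^0(Q,M^\natural)$.}
Since $M$ is projective over $G$, a map $M\to\Sigma$ which is a relative trace from $G$ factors through a projective module. It is therefore zero, as $M$ is indecomposable and not projective. So $\hat H^0(Q,M^\natural)$ is the socle of $M^\natural$.

\medskip\noindent$2.$ \emph{For $M\in\mathcal P$ and $Q_1<Q$, the $kQ_1$-module $M^\natural$ is the sum of a free module and a module of bounded dimension.}
We first show, by descending induction, that $\Br_R(j)$ has bounded size in $kC_G(R)$ for $1\neq R\leq Q$. For $R=Q$ it is primitive. For $R<Q$, decompose it into primitive idempotents $j_a$ of $(kC_G(R))^{N_Q(R)}$. These have bounded size, by Green's theorem and by the induction hypothesis for $N_Q(R)/R$ acting on $(\bG^R)^\circ$. Since $R$ is not a vertex of $M$, the module $M[R]$ has no projective summand over $N_{\hat G}(R)/R$ \cite{broue}. So each $j_a$ has $\Br_{R'}(j_a)\neq0$ for some $R<R'\leq N_Q(R)$. The number of the $j_a$ is thus at most $\sum_{R'}|\Br_{R'}(j)|$, which is bounded.

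Now decompose $j$ in $(kG)^{Q_1}$. Every summand has bounded size. Boundedly many of them have a non-zero image under some $\Br_R$ with $1\neq R\leq Q_1$. The other ones contribute free $kQ_1$-modules to $j\Sigma$.

\medskip\noindent$3.$ Let $M\in\mathcal P$ and $\bC=(\bG^Q)^\circ$. The indecomposable projective $kC_G(Q)$-module $M[Q]$ is induced from a projective $k\bC^F$-module, unique up to conjugacy. We call the depth $\delta$ of the latter the depth of $M$. \emph{There is a complex $C$ of $p$-permutation $k\hat G$-modules, projective over $G$ and lying in bounded degrees, such that:}
\begin{itemize}
\item \emph{the number $\|\mathrm{Res}_GC\|$ is bounded;}
\item \emph{the pieces of $C$ in $\mathcal P$ are bounded in number and include $M$;}
\item \emph{they have depth at most $\delta$, and those of depth $\delta$ lie in degree $\delta$.}
\end{itemize}

Choose a Borel subgroup $\bS\bU$ of $\bC$ and a character $\theta$ of $\bS^F$ such that $\dim Y_\bU=\delta$ and $M[Q]$ is induced from a piece of $\RG_c(Y_\bU)e_\theta$. Put $\bL=C_\bG(\bS)$. A generic cocharacter of $\bS$ in the chamber of $\bU$ defines a $Q$-stable parabolic subgroup $\bL\bV$ of $\bG$ with $\bV^Q=\bU$. Put $\bL'=[\bL,\bL]\,[Z(\bL)^\circ,Q]$. As $(\bL^Q)^\circ=\bS$, we have $\bL=\bL'\bS$, and $\bL'^Q$ is a finite $p$-group of bounded order. Consider
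\[Y=\{g\bV\in\bG/\bV\ ;\ \cL(g)\in\bV\bL'F(\bV)\},\]
with $\hat G$ acting on the left and $\bS^F$ on the right. Let $C$ be the summand cut out by $e_\theta$ of the complex (R1) of $Y$. The stabilizers in $G$ are $\ell$-groups, so its terms are projective over $G$.

Choose an $F$-stable Borel subgroup $\bT\bU_0$ of $\bL$, with $\bT$ $F$-stable, and put $\bT'=\bT\cap\bL'$ and $\bU_1=\bU_0\bV$. The Bruhat decomposition of $\bL'$ stratifies $Y$. By Lang's theorem in $\bT'$, the stratum of $u$ is a $\bU_0$-torsor over
\[Y(\dot u)\times_{\bT'^{uF}}\bT',\qquad Y(\dot u)=\{g\bU_1\ ;\ \cL(g)\in\bU_1\dot uF(\bU_1)\}.\]
The perfect complex $\RG_c(\bT')$ of $k\bT'^{uF}$-modules has $2^{\dim\bT'}$ pieces, all equal to the projective cover of $k$. The index of $\bT'^{uF}\bS^F$ in $\bT^{uF}$ is a power of $p$, because $\bT'\cap\bS$ is a $p$-group. So at most one character $\eta:\bT^{uF}\to k^\times$ is trivial on $\bT'^{uF}$ and extends $\theta$. Hence $\mathrm{Res}_GC$ is an iterated extension of boundedly many shifts of complexes $\RG_c(Y(\dot u))e_\eta$. Proposition \ref{dl} gives the first property.

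Let $Q'$ be a complement of $G$ in $\hat G$. The pieces of $C$ with vertex $Q'$ correspond, degree by degree, to the pieces of $C[Q']$. So we compute $Y^{Q'}$. By coprime action, a coset fixed by $Q'$ contains an element $g$ with $gQg^{-1}=Q'$, unique modulo $\bU$. Then $\cL(g)$ centralizes $Q$. If $\bV^-$ is opposite to $\bV$, multiplication is a $Q$-equivariant bijection from $(\bV\cap F(\bV^-))\times\bL'\times F(\bV)$ to $\bV\bL'F(\bV)$. Hence $\cL(g)\in\bU aF(\bU)$ for a unique $a\in\bL'^Q$. This cuts $Y^{Q'}$ into open and closed parts indexed by $a$.

If the part of $a$ is not empty, Lang's theorem in $\bC$ gives $g_0$ with $g_0Qg_0^{-1}=Q'$ and $\cL(g_0)=a$. In particular $a$ determines $Q'$ up to $G$-conjugacy. Since $a$ centralizes $\bS$ and normalizes $F(\bU)$, conjugation by $g_0$ commutes with $F$ on $\bS$, and the variety $Y_{g_0\bU g_0^{-1}}$ of $(\bG^{Q'})^\circ$ has dimension $\delta$. The map $g\mapsto gg_0^{-1}$ identifies the part of $a$ with the $C_G(Q')$-variety induced from this one. For $Q'=Q$ and $a=1$ we recover $Y_\bU$. The two remaining properties now follow from Proposition \ref{dl}, from (R3) and from Green's theorem.

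\medskip\noindent$4.$ We bound $\dim M^\natural$ by induction on $\delta\leq\dim\bG$, using products of Bocksteins in the manner of Serre and Carlson \cite{carlson}. Take $C$ without contractible summands. For each maximal subgroup $Q_1$ of $Q$, let $\beta_{Q_1}\in H^2(Q,k)$ be the class of an exact sequence
\[0\to k\to k[Q/Q_1]\to k[Q/Q_1]\to k\to0.\]
Let $\zeta$ be the product of these classes. It annihilates the Tate cohomology of every module induced from a proper subgroup.

The complex $C^\natural$ has homology of bounded total dimension, in bounded degrees. A piece of $C$ outside $\mathcal P$ contributes to $C^\natural$ a summand of a module induced from a proper subgroup. So, for $i\neq\delta$, the module $(C^i)^\natural$ is a sum of such modules and of a module of bounded dimension. In the stable category, $(C^\delta)^\natural$ is an iterated extension of a bounded number $N$ of objects, each a bounded shift of $C^\natural$ or of some $(C^i)^\natural$ with $i\neq\delta$. On the Tate cohomology of each of them, $\zeta$ has bounded rank in any bounded range of degrees. By the long exact sequences, $\zeta^N$ has bounded rank on $\hat H^0(Q,(C^\delta)^\natural)$, hence on its summand $\hat H^0(Q,M^\natural)$.

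On the other hand, the kernel of $\beta_{Q_1}$ on $\hat H^i(Q,M^\natural)$ has dimension at most $\dim\hat H^i(Q_1,M^\natural)+\dim\hat H^{i+1}(Q_1,M^\natural)$. By Step 2, the kernel of $\zeta^N$ on $\hat H^0(Q,M^\natural)$ also has bounded dimension. So $\hat H^0(Q,M^\natural)$ has bounded dimension, and Step 1 concludes.
\end{proof}

\section{Blocks of quasi-simple groups.}\label{qs}
\subsection{Transfer along bimodules.}
Let $G\trianglelefteq\hat G$ be finite groups such that $\hat G/G$ is a $p$-group. A \emph{test module} is an indecomposable module $M\in\cD(\hat G)$ which is projective over $G$. We denote by $|M|$ the number of indecomposable summands of $\mathrm{Res}_GM$, and by $\Phi_M$ the ordinary character of this projective module. For a character $\psi$ of $G$, not necessarily irreducible, let
\[t(\psi)=\max_M\,\langle\Phi_M,\psi\rangle,\]
where $M$ runs through the test modules.

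If $\hat G=G\rtimes Q$ and $j$ is primitive in $(kG)^Q$, then $kGj$ is a test module. Conversely, a vertex $R$ of a test module $M$ meets $G$ trivially. So $M\mid\Ind_{GR}^{\hat G}(kGj\otimes V)$, where $V$ is a source inflated to $GR$ and $j$ is primitive in $(kG)^R$. Hence
\begin{equation}\label{test}
|M|\leq n^2c(n)\,\nu_{\hat G}(b)\qquad\text{if }|\hat G:G|\leq n\text{ and }bM\neq0.
\end{equation}

Let $L\trianglelefteq\hat L$ be a second pair, with an isomorphism $\hat G/G\cong\hat L/L$, and let $\Gamma\leq\hat G\times\hat L$ be the fibre product. An $\cO\Gamma$-lattice $X$ is \emph{admissible} if it is projective over $L$ and $k\otimes X\in\cD(\Gamma)$. We view it as an $\cO G$-$\cO L$-bimodule. By the closure properties of $\cD$, the functor $X\otimes_L-$ sends $\cD(\hat L)$ to $\cD(\hat G)$, and tensor products of admissible bimodules are admissible. We write $X^*\psi$ for the image of a character $\psi$ of $G$ under the adjoint of $X\otimes_L-$.

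\begin{lemma}\label{transfer}
Let $X$ be admissible. For $\chi\in\mathrm{Irr}(G)$, the number
\[z(\chi)=\frac{|G|\,(X^*\chi)(1)}{|L|\,\chi(1)}\]
belongs to $\cO$. If it is a unit and $M$ is a test module with $\langle\Phi_M,\chi\rangle\neq0$, then $M\mid X\otimes_LM'$ for a test module $M'$ of $\hat L$. If $z$ takes unit values on all the irreducible constituents of $\psi$, then $t(\psi)\leq t(X^*\psi)$.
\end{lemma}
\begin{proof}
Let $X^*$ be the $\cO$-dual of $X$. Compose the structure map $\cO G\to\End_L(X)\cong X\otimes_LX^*$ with the map $x\otimes\xi\mapsto\sum_g\xi(g^{-1}x)g$. Both are equivariant for the fibre product of $\hat G$ with itself. The composite is multiplication by $|L|^{-1}\sum_g\mathrm{tr}(g^{-1},X)\,g\in Z(\cO G)$, on which the central character of $\chi$ takes the value $z(\chi)$.

If $z(\chi)$ is a unit and $\chi$ occurs in $\Phi_M$, this element induces an endomorphism of $M$ which is not nilpotent, hence is invertible. So $M\mid X\otimes_L(X^*\otimes_GM)$. The module $X^*\otimes_GM$ is a sum of test modules, which gives $M'$. Finally, a projective summand of the reduction of a lattice lifts to a summand of the lattice. Therefore $\langle\Phi_M,\psi\rangle\leq\langle\Phi_{M'},X^*\psi\rangle$ for every $\psi$.
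\end{proof}

\subsection{Jordan decomposition.}
We first make field automorphisms algebraic by restriction of scalars, a device of Digne which is also used by Ruhstorfer \cite{ruh}.

\begin{lemma}\label{model}
Let $K=\bK^{F_K}$ be quasi-simple, with $\bK$ simple and simply connected, and let a $p$-group $Q$ act on $K$. There is a connected reductive group $\bG$ with connected centre, a Steinberg endomorphism $F$ and an algebraic action of $Q$ commuting with $F$, such that:
\begin{itemize}
\item $[\bG,\bG]=\bK^m$ with $m\leq|Q|$, and $F$ permutes the factors transitively;
\item $[\bG,\bG]^F\cong K$, compatibly with $Q$.
\end{itemize}
If $\bK$ has no exceptional isogeny, then $F$ is a Frobenius endomorphism.
\end{lemma}
\begin{proof}
We have $\Aut(K)=\bK_{ad}^{F_K}\rtimes(\mathcal A/\langle F_K\rangle)$, where $\mathcal A$ is generated by the standard bijective endomorphisms of $\bK$ which commute with $F_K$. The preimage in $\mathcal A$ of the image of $Q$ is abelian. Write it as $\langle F_1\rangle\times\Gamma_1$, where $F_1$ is a Steinberg endomorphism and $\Gamma_1$ consists of graph automorphisms. Then $F_K=F_1^m\gamma$ with $\gamma\in\Gamma_1$ and $m\leq|Q|$.

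All these maps extend to $\tilde\bK=(\bK\times\bT)/Z(\bK)$, where $\bT$ is the standard maximal torus. On $\bG=\tilde\bK^m$ let $\pi(g_1,\dots,g_m)=(g_2,\dots,g_m,\gamma^{-1}g_1)$ and $F=\pi^{-1}F_1$. The first projection identifies $\bG^F$ with $\tilde\bK^{F_K}$, and $\pi$ with $F_1$. We let $F_1$ act through $\pi$, the group $\Gamma_1$ diagonally, and $\bK_{ad}^{F_K}\cong\bG_{ad}^F$ by conjugation. As $\pi^m\gamma=1$, this defines an action of $Q$.
\end{proof}

By Theorem \ref{smalldim} for $[\bG,\bG]$, the numbers $\nu(b)$ are bounded on all blocks of the groups $K$ of bounded Lie rank.

Let now $\hat\bG$ be an algebraic group with reductive identity component $\bG$. Suppose that $\hat\bG/\bG$ is a $p$-group on which the Frobenius endomorphism $F$ acts trivially. Let $\bL\bV$ be a parabolic subgroup of $\bG$ with $\bL$ $F$-stable. Let $s$ be a semisimple $p'$-element of $\bL^{*F}$ with $C_{\bG^*}(s)\leq\bL^*$, and let $e=e_s\in\cO L$. By Th\'eor\`emes 11.7 and 11.8 of \cite{br}, the map $\RG_c(Y_\bV)e\to\RG(Y_\bV)e$ is an isomorphism, and
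\[X=H_c^{\dim Y_\bV}(Y_\bV,\cO)e\]
induces a Morita equivalence between $\cO Le$ and $\cO Ge_s$. Corresponding blocks have a common defect group (\S7 of \cite{bdr}).

\begin{prop}\label{jordan}
Let $\hat L\leq\hat G$ be a subgroup which normalizes $\bL$ and $\bV$ and fixes $e$, with $\hat L\cap G=L$ and $\hat LG=\hat G$. Then $X$ is admissible.
\end{prop}
\begin{proof}
The fibre product $\Gamma$ acts on $Y=Y_\bV$ by $(x,y)\,g\bV=xgy^{-1}\bV$. It acts through $\hat L$ on $\bV$ and on $\mathfrak n=\Lie\bV/\Lie(\bV\cap F(\bV))$. Let $R\leq\Gamma$ be a $p$-subgroup. By coprime action, every coset fixed by $R$ contains an element $g$ fixed by $R$, and then $\cL(g)\in\bV^RF(\bV^R)$. The Lang map is \'etale, so $Y^R$ is empty or smooth of pure dimension $d_R=\dim\mathfrak n^R$.

We claim that $H^*_c(Y^R)\Br_R(e)\to H^*(Y^R)\Br_R(e)$ is bijective. This holds for $R=1$. Suppose it holds for a subgroup $R_1$ of index $p$ in $R$, and put $\bar R=R/R_1$. This group acts freely on $Y^{R_1}\setminus Y^R$. So the restriction maps from $Y^{R_1}$ to $Y^R$ have cones which are perfect over $k\bar R$, both for $\RG_c$ and for $\RG$. This gives the Smith isomorphism
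\[\hat H^*(\bar R,\RG_c(Y^{R_1}))\cong\hat H^*(\bar R,k)\otimes H^*_c(Y^R),\]
and a compatible one for $\RG$. The algebra $(kC_\Gamma(R_1))^{\bar R}$ acts on the left side. Relative traces from the trivial group act as zero, so $\Br_{R_1}(e)$ acts as $1\otimes\Br_R(e)$. The claim follows.

As $Y^R$ is quasi-affine, the map $H^i_c(Y^R)\to H^i(Y^R)$ factors through the corresponding map for the intersection cohomology of an affine variety. By Artin's vanishing theorem it is zero for $i\neq d_R$. Let $C$ be the summand cut out by $e$ of the complex (R1) of $Y$. We have shown that each $C[R]$ has homology only in degree $d_R$.

Restrict to a Sylow $p$-subgroup of $\Gamma$, and lift $\mathfrak n$ to a complex representation. Let $C'$ be the reduced cellular chain complex of its one-point compactification, placed in non-positive degrees (compare \cite{yalcin}). All the Brauer quotients of $C\otimes C^*$ and of $C\otimes C\otimes C'$ have homology only in degree $0$. A bounded complex of $p$-permutation modules with this property is homotopy equivalent to a $p$-permutation module (\S6 of \cite{bouc}). So, for $\bar X=k\otimes X$, both $\bar X\otimes\bar X^*$ and $\bar X\otimes\bar X$ are permutation modules. The sources of $\bar X$ are thus endo-permutation modules of order at most $2$.
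\end{proof}

A \emph{datum} is a pair $(\hat\bG,s)$, with $\hat\bG$ as above, satisfying three conditions: the centre of $\bG$ is connected; the group $[\bG,\bG]$ is simply connected, with its simple factors permuted transitively by $F$; and the idempotent $e_s$ of $G$ is fixed by $\hat G$.

Choose a pair $(\bT,\theta)$ corresponding to $s$, and view $\theta$ as a character of the cocharacter lattice of $\bT$. The system $\Psi=\{\alpha\ ;\ \theta(\alpha^\vee)=1\}$ is dual to the root system of $C_{\bG^*}(s)$. We choose the pair so that $\Psi$ has an $F$-stable basis $\Delta$. As the centre is connected, the stabilizer of $(\bT,\theta,\Delta)$ in $\bG$ is $\bT$. By Lang's theorem, such triples are unique up to $G$-conjugacy. Hence the stabilizer $\hat T$ of the triple in $\hat G$ satisfies $\hat TG=\hat G$ and $\hat T\cap G=T$.

For $J\subseteq\Delta$ stable under $F$ and $\hat T$, let $\bL_J\supseteq\bT$ be the Levi subgroup whose roots are those in $\mathbb QJ$, and let $\hat L_J=L_J\hat T$. The element $s$ is isolated in $\bL_J^*$.

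\begin{lemma}\label{levi}
\begin{enumerate}
\item If the Dynkin diagram of a simple factor of $\bG$ has no automorphism of order $p$, there is an admissible bimodule for $(\hat G,\hat L_J)$ which induces $\pm R_{\bL_J}^\bG$ on $\cE(L_J,s)$.
\item For $J=\Delta$, such a bimodule exists for every datum, and it induces the Morita equivalence of \cite{br}.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The stabilizer in $\hat T$ of a simple factor acts on the roots of this factor through a $p$-subgroup of its Weyl group. This subgroup fixes the restriction of $\theta$ to the coroot lattice, which has order prime to $p$. So it lies in the Weyl group of $\Psi$. As it preserves $\Delta$, it is trivial. By making a choice in one factor of each orbit, we obtain a $\hat T$-stable parabolic subgroup with Levi complement $\bL_J$.

Let $\lambda\in\mathbb Q\Delta^\vee$ take the value $0$ on $J$ and $1$ on $\Delta\setminus J$. It defines a parabolic subgroup $\mathbf M\bV$ stable under $F$ and $\hat T$, with $\bL_J\leq\mathbf M$ and $C_{\mathbf M^*}(s)\leq\bL_J^*$. We take the tensor product of $\cO[G/\bV^F]$ with the bimodule of Proposition \ref{jordan} for $\bL_J\leq\mathbf M$. If $J=\Delta$, then $\mathbf M=\bG$.

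(2) There remain the types $A$, $D$, $E_6$ with $p=2$, and $D_4$ with $p=3$. We may assume that $\bL_\Delta\neq\bG$. Then $\bL_\Delta$ has no bad prime other than $p$, so the isolated $p'$-element $s$ is central in $\bL_\Delta^*$. Thus $\Psi$ is the root system of $\bL_\Delta$, and $\theta$ is trivial on every cocharacter in $\mathbb Q\Delta^\vee$.

For a root $\alpha\notin\Psi$, the value of $\theta$ on $\sum_{x\in\hat T/T}x\alpha^\vee$ is $\theta(\alpha^\vee)^{|\hat T:T|}\neq1$. So this sum is not in $\mathbb Q\Delta^\vee$. A generic $\hat T$-invariant linear form vanishing on $\Delta^\vee$ therefore defines a $\hat T$-stable parabolic subgroup with Levi complement $\bL_\Delta$, and Proposition \ref{jordan} applies.
\end{proof}

\subsection{Blocks of central defect.}
Salminen \cite{salminen} studied the following statement for odd $p$, in connection with nilpotent blocks.

\begin{prop}\label{good}
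Let $K$ be the universal cover of a simple group, or a group $\bK^{F_K}$ with $\bK$ simple and simply connected. The simple module $S_0$ of a block $b$ of $kK$ with central defect group is good.
\end{prop}
\begin{proof}
Let $Q$ be a $p$-group acting on $K$ and fixing $S_0$. The algebra $\End_k(S_0)$ is a block of $k[K/O_p(K)]$, so $S_0$ is an endo-permutation $kQ$-module. We use two criteria.
\begin{itemize}
\item[(i)] $S_0$ is $Q$-good if the image of $Q$ in $\Out(K)$ is cyclic. Indeed, put $H=K\rtimes Q$. Then $S_0$ is a module for $H/O_p(H)$ whose vertex meets the image of $K$ trivially, and $H/KO_p(H)$ is the image of $Q$ in $\Out(K)$. The Dade group of a cyclic group is finite.
\item[(ii)] $S_0$ is good if $S_0^*$ is a Galois conjugate of $S_0$. Indeed, the relative syzygies generate a subgroup of finite index in any Dade group \cite{bouc06}, and they are defined over $\mathbb F_p$. So a class which is Galois conjugate to its opposite has finite order.
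\end{itemize}

Criterion (i) settles the sporadic groups, the Tits group and the alternating groups other than $A_6\cong PSL_2(9)$. In defining characteristic $S_0$ is the Steinberg module, and (ii) applies. Suppose that an exceptional multiplier acts non-trivially on $S_0$. Then $\Out(K)$ has cyclic Sylow $p$-subgroups, except for $PSL_2(9)$ and $PSU_4(3)$ with $p=2$. In these two cases the stabilizer in $\Out(K)$ of the central character has order $2$, so (i) applies again. The groups $\bK^{F_K}$ which are not quasi-simple are solvable or have a cyclic outer automorphism group.

We are left with quasi-simple groups $K=\bK^{F_K}$ in characteristic $\ell\neq p$, in the following cases: type $A$; types $B$, $C$, $D$, $E_6$, $E_7$ with $p=2$; and the groups $D_4(q)$ and $E_6^\varepsilon(q)$, the latter with $3\mid q-\varepsilon$, for $p=3$. We argue by induction on the rank of $\bK$.

Suppose that $b$ is not isolated. Take $\bG$ as in Lemma \ref{model}. By Lemma \ref{clifford}, it is enough to show that every simple module $S$ of $G\rtimes Q$ over $S_0$ is in $\cD$. Since $S$ is induced from the stabilizer of a block of $G$, we may assume that $Q$ fixes this block. By Lemma \ref{levi}(2) we have $S\cong X\otimes_{L_\Delta}S'$ for a simple module $S'$ of $\hat L_\Delta$. The group $N=[\bL_\Delta,\bL_\Delta]^F$ is contained in $K$, and the equivalence preserves defect groups. So the blocks of $N$ under $S'$ have central defect. Now $N$ is a direct product of groups of smaller rank, and $\hat L_\Delta/N$ is solvable. By induction and Lemma \ref{clifford}, the module $S'$ is in $\cD$, hence so is $S$.

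Suppose that $b$ is isolated. Then $S_0$ is the reduction of a character $\psi\in\cE(K,s)$ with $|K|_p/\psi(1)_p=|Z(K)|_p$. If $s\neq1$, the connected centralizer of $s$ has type $A_2^3$ or $A_2A_5$ (in $E_6$ or $E_7$, with $p=2$), or type $A_1^4$ or $A_1A_5$ (in $D_4$ or $E_6$, with $p=3$). The hook formula shows that $|K|_p/\psi(1)_p$ is then at least $4$, $4$, $3$, $3^5$ respectively. This exceeds $|Z(K)|_p$.

So $\psi$ is unipotent, and we use the known degrees and character fields (Chapter 4 of \cite{gm}). In our cases $\psi$ is real, unless it lies in the Harish-Chandra series of $E_6^\varepsilon[\zeta_3^{\pm1}]$ or is a cuspidal character of $E_7$. The latter have degree prime to $\Phi_2$ as polynomials, so they do not have central $2$-defect. The former have values in $\mathbb Q(\zeta_3)$, where complex conjugation is the Frobenius automorphism at $2$. For $p=3$ they do not have central defect, since their degrees are prime to $\Phi_3\Phi_6$ as polynomials. So (ii) always applies.
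\end{proof}

\subsection{Isolated blocks of classical groups.}
Let $p$ be odd. Call a datum \emph{classical} if $s$ is isolated and the simple factors of $\bG$ have classical type and rank at least $5$. Up to isogeny and a central torus, $C_{\bG^*}(s)^F$ is then a product of one or two classical groups, which we call the \emph{factors of $s$}. If there are two, they have type $B$, $C$ or $D$ over the same field.

\begin{lemma}\label{stable}
For a classical datum, $\hat T$ stabilizes every $F$-stable subset of $\Delta$, and $\hat G$ fixes every character in $\cE(G,s)$.
\end{lemma}
\begin{proof}
Let $x\in\hat T$. For some $a$, the permutation $xF^{-a}$ of the roots preserves each simple factor. It preserves $\Delta$, and in classical type the automorphisms of the root system which preserve the basis of an isolated subsystem form a $2$-group. So $x$ acts with order a power of $2$ on the $F$-orbits in $\Delta$, and on the $F$-classes of the Weyl group of $\Psi$. As $\hat T/T$ is a $p$-group, both actions are trivial. Hence $x$ fixes the Deligne--Lusztig characters of the series. The irreducible characters are determined by their multiplicities in these (\S4.5 of \cite{gm}).
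\end{proof}

Consider a factor of $s$, defined over $\mathbb F_q$. We encode the partition or symbol labelling a unipotent character as a set $\Lambda$ of \emph{beads} in a set $\Omega$. All very negative positions are beads and all very positive ones are gaps. Define commuting permutations $\tau$ and $\rho$ of $\Omega$, and a number $q_0$, as follows. Orders are taken modulo $p$.
\begin{itemize}
\item Type $A$: $\Omega=\mathbb Z$, $\tau(i)=i-1$, $\rho(i)=i-e$ where $e$ is the order of $q$, and $q_0=q$.
\item Type ${}^2A$: $\Omega=\mathbb Z$, $\tau(i)=i-2$, $\rho(i)=i-e$ where $e$ is the order of $-q$, and $q_0=q^2$.
\item Symbols: $\Omega=\mathbb Z\times\{\pm\}$, $\tau(i,\pm)=(i-1,\pm)$ and $q_0=q$. Let $\sigma$ change the sign. Then $\rho=\tau^d$ if $q$ has odd order $d$, and $\rho=\sigma\tau^d$ if $q$ has order $2d$.
\end{itemize}
The orbits of $\tau$ are the \emph{rows}. Each row displays a partition, and the \emph{boxes} of $\Lambda$ are those of these partitions. The orbits of $\rho$ are the \emph{runners}. They are permuted by $\tau$ in one or two cycles, whose length is the order of $q_0$. An \emph{inversion} of length $a>0$ is a bead $\omega$ together with a gap at $\rho^a\omega$. The \emph{weight} is the number of inversions. The \emph{core} is obtained by sliding the beads along $\rho$ as far as possible.

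The symbols $\Lambda$ and $\sigma\Lambda$ label the same character. If $\sigma\Lambda=\Lambda$, there are two characters with this label, and we let $\Lambda$ denote their sum. A choice of labels for the factors of $s$ thus gives a sum of at most four characters of $\cE(G,s)$, of equal degrees. We denote it by $\chi_\Lambda$, displaying only the label which varies. Jordan decomposition commutes with Lusztig induction for these groups (\S4.7 of \cite{gm}). We use three further facts.
\begin{itemize}
\item[(C1)] The characters of $\cE(G,s)$ in a given block have the same cores, up to $\sigma$. If their total weight is $w$, a defect group meets $[\bG,\bG]^F$ in a group of rank at least $w-1$. Indeed it contains the $p$-part of the centre of the Levi subgroup in the associated cuspidal pair \cite{fs,ce99}.
\item[(C2)] For a general linear, unitary, symplectic or special orthogonal group, the $p$-part of the quotient of the group order by a unipotent degree is $\prod(q^{p-1}-1)_p\,a_p$. The product is over the lengths $a$ of the inversions. This is the hook formula (Chapter 4 of \cite{gm}).
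\item[(C3)] The partitions in the rows label a character of the relative Weyl group, and Harish-Chandra restriction corresponds to restriction in these groups (Howlett--Lehrer, see \S3.2 of \cite{gm}).
\end{itemize}
By (C3) and Pieri's rule, restricting to a Levi subgroup with a factor $GL_u(q_0)$ and taking $SL_u(q_0)$-invariants sends $\Lambda$ to the sum of the labels obtained by removing a \emph{horizontal $u$-strip}. This means making $u$ steps $\omega\to\tau\omega$ in all, each bead moving only through gaps of $\Lambda$.

Call a position $\omega$ \emph{removable} if it is a bead and $\tau\omega$ is a gap, and \emph{addable} if it is a gap and $\tau\omega$ is a bead. For a runner $x$, let $\kappa_x$ be the number of removable positions on $x$ minus the number of addable ones. It depends only on the core. The sum of the $\kappa_x$ over a cycle of runners is $-1$ or $-2$.

\begin{lemma}\label{abacus}
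Let $\Lambda$ have weight at most $w$, where $w\geq2$, and suppose that $\kappa_x\geq5w$. Let $\Lambda'$ be obtained by moving each removable bead of $x$ one step. If $\Lambda$ is a symbol with $\kappa_{\sigma x}\geq w$, do the same on $\sigma x$. Let $u$ be the number of beads moved.
\begin{enumerate}
\item $\Lambda'$ has the same inversion lengths as $\Lambda$, and has at least $8$ boxes.
\item If $\Lambda''$ is obtained from $\Lambda$ by removing a horizontal $u$-strip, and has the core of $\Lambda'$ or (for symbols) of $\sigma\Lambda'$, then $\Lambda''=\Lambda'$.
\end{enumerate}
\end{lemma}
\begin{proof}
As $\kappa_x>0$, the cycles have length at least $2$. A removable and an addable position on a runner $y$ give an inversion on $y$ or on $\tau y$, so the product of their numbers is at most $w$. Hence $y$ has no addable position if $\kappa_y\geq w$. It has at most $w$ removable positions if $\kappa_y<w$, and none if $\kappa_y\leq-w$. So the move exchanges the contents of $x$ and $\tau x$, and possibly those of $\sigma x$ and $\tau\sigma x$. The result has at least $10$ addable positions, hence at least $8$ removable ones. This proves (1).

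Let $a_y$ be the number of steps which start on $y$ in the passage to $\Lambda''$. For symbols, identify for the moment $y$ with $\sigma y$. The runner $y$ gains $a_{\tau^{-1}y}-a_y$ beads, and this number is determined by the core. So $a$ differs from the corresponding function for $\Lambda'$ by a constant on each cycle. These constants have sum zero. If there are two cycles, the constants are non-negative, because the function for $\Lambda'$ vanishes somewhere on each cycle. So they vanish. For partitions, all steps therefore start on $x$, and $\Lambda''=\Lambda'$.

For symbols, all steps start on $x$ or on $\sigma x$. Let $v$ be the number which start on $\sigma x$. Suppose first that $\tau x\neq\sigma x$. Then only removable beads move, each by one step. If $\kappa_{\sigma x}\geq w$, they must all move. Otherwise $v\leq w$, and $\kappa_x(\Lambda'')=-\kappa_x+2v$. If the core is that of $\Lambda'$, this gives $v=0$. If it is that of $\sigma\Lambda'$, it gives $\kappa_{\sigma x}=-\kappa_x+2v\leq-w$. Then $\sigma x$ has no removable position, and again $v=0$.

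Suppose now that $\tau x=\sigma x$. There are two runners, and $\kappa_{\sigma x}=-\kappa_x-2$, so $\sigma x$ has no removable position. A step from $\sigma x$ is then made by a bead which came from $x$, and it ends in a gap forming an inversion with that bead. So $v\leq w$, and $\kappa_x(\Lambda'')=-\kappa_x+4v$ is negative. Since $\kappa_x(\sigma\Lambda')=\kappa_x-2$ is positive, the core is that of $\Lambda'$, and $v=0$.
\end{proof}

\begin{prop}\label{classical}
Consider a classical datum with $|\hat G:G|\leq n$. If the labels of $\chi_\Lambda$ have weight at most $w=r+2$, then $t(\chi_\Lambda)$ is bounded.
\end{prop}
\begin{proof}
$1.$ Suppose that one label has a runner with $\kappa_x\geq5w$, and take $\Lambda'$ and $u$ from Lemma \ref{abacus}. Let $J\subset\Delta$ define the Levi subgroup which splits off $GL_u(q_0)$ from this factor of $s$. By Lemma \ref{stable}, $J$ is $\hat T$-stable. Let $\mathbf N$ be the product of the corresponding simple factors of type $A_{u-1}$ of $\bL_J$. Then $\theta$ is trivial on the cocharacters of $\mathbf N$, and $\hat\bG'=\bL_J\hat T/\mathbf N$ is again a classical datum.

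Let $c$ be the sum of the blocks of $G'$ which contain a constituent of $\chi_{\Lambda'}$. By Lemma \ref{stable} it is $\hat G'$-stable. Let $X$ be the tensor product over $L_J$ of the bimodule of Lemma \ref{levi}(1) with $\cO G'c$. It is admissible. By (C1), (C3) and Lemma \ref{abacus}(2), we have $X^*\chi_\Lambda=\chi_{\Lambda'}$.

The two characters of a degenerate symbol have images of equal degrees, since the graph automorphism exchanges them. The connected centre of the centralizer of $s$ has only gained a torus of order $q_0-1$, which is prime to $p$. By (C2) and Lemma \ref{abacus}(1), the function $z$ therefore takes unit values on all constituents of $\chi_\Lambda$. Lemma \ref{transfer} gives
\[t(\chi_\Lambda)\leq t(\chi_{\Lambda'}).\]

\noindent$2.$ We repeat this as long as possible, and so we may assume that all $\kappa_x$ are less than $5w$. Then all $|\kappa_x|$ are bounded. So, on the runners of a given cycle, the passage from beads to gaps takes place in an interval of bounded length. Hence the number of boxes is bounded.

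If there is one cycle, the factors of $s$ have bounded rank, and so has $[\bG,\bG]$. In that case put $J=\Delta$, $\bL_J=\bG$ and $X=\cO Ge_s$, so that $z=1$.

Suppose there are two cycles. Then $\rho$ is a power of $\tau$. For each factor of $s$, let $\lambda$ and $\mu$ be the partitions in the rows, and let $m=|\lambda|+|\mu|$. Let $J$ split off $GL_m(q_0)$ from each factor, and let $X$ be given by Lemma \ref{levi}(1). By (C3), the restriction of $\Lambda$ is the product of a cuspidal character with the character of $GL_m(q_0)$ which is Harish-Chandra induced from $\chi_\lambda\otimes\chi_\mu$. The cuspidal label has no inversion. The hooks of $\lambda$ and $\mu$ of length divisible by the order of $q_0$ are exactly the inversions of $\Lambda$.

Let $\chi$ be an irreducible constituent of $\chi_\Lambda$. Up to a power of $\ell$, the number $z(\chi)$ is the product of the corresponding numbers for the factors of $s$. These are $p$-integral, and by (C2) they are units for non-degenerate labels. For a non-empty degenerate symbol there are two choices of $GL_m(q_0)$, exchanged by the graph automorphism. The two resulting numbers add up to a unit, so one of them is a unit. Thus we can choose $J$ such that $z(\chi)$ is a unit.

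\noindent$3.$ In both cases $t(\chi)\leq t(X^*\chi)$, and $X^*\chi$ is a sum of boundedly many irreducible characters $\psi$. The group $N=[\bL_J,\bL_J]^F$ is the product of boundedly many groups of bounded Lie rank and possibly of one further classical group. On the latter, the constituents of $\psi$ have defect zero, by (C2). By Theorem \ref{smalldim}, Proposition \ref{good} and Lemmas \ref{product} and \ref{layer}, the number $\nu_{\hat L_J}$ is bounded on the block of $\psi$. So $|M|$ is bounded for the test modules which meet this block, by \eqref{test}.

The restriction of $\psi$ to $N$ is multiplicity free (\S1.7 of \cite{gm}). It has boundedly many constituents: a simple factor contributes at most the order of its centre, and a unitary factor on which the character is unipotent contributes only one. By Proposition \ref{dl}(1), the reduction of $\psi$ has bounded length. As $\langle\Phi_M,\psi\rangle$ is at most $|M|$ times this length, $t(\psi)$ is bounded.
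\end{proof}

\subsection{The general case.}
\begin{prop}\label{lie}
The number $\nu(b)$ is bounded on the blocks $b$ of rank at most $r$ of the groups $K=\bK^{F_K}$, with $\bK$ simple and simply connected in characteristic $\ell\neq p$.
\end{prop}
\begin{proof}
The case of bounded Lie rank is known, so let $\bK$ be classical of large rank. Take $\bG$ as in Lemma \ref{model}. By Lemma \ref{layer}, it is enough to treat a block $B$ of $G$ covering $b$ and a $p$-group $Q$ of order at most $n$ which acts algebraically on $\bG$, commutes with $F$ and fixes $B$. This gives a datum $(\bG\rtimes Q,s)$, and we have to bound $|M|$ for the test modules $M$ in $B$.

Suppose first that $s$ is isolated. If $p=2$, then $b$ is unipotent, hence principal (Theorem 21.14 of \cite{ce}), and the rank of $\bK$ is bounded. If $p$ is odd, (C1) shows that $B$ contains boundedly many characters $\chi\in\cE(G,s)$, all of weight at most $r+1$. By (R4) we have $|M|\leq\sum_\chi t(\chi)$, and Proposition \ref{classical} applies.

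In general, apply Lemma \ref{transfer} to the Morita bimodule of Lemma \ref{levi}(2), for which $z(\chi)$ is a power of $\ell$. We obtain $|M|\leq|M'|$ for a test module $M'$ in the corresponding block $B'$ of $L_\Delta$. Since $B$ and $B'$ have a common defect group, $B'$ covers a block of rank at most $r$ of $N=[\bL_\Delta,\bL_\Delta]^F\leq K$. This block is a tensor product of isolated blocks of groups of simple and simply connected type. The first case, Proposition \ref{good} and Lemmas \ref{product} and \ref{layer} bound $\nu_{\hat L_\Delta}(B')$. Then \eqref{test} bounds $|M'|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bound}]
Statement (a) of Proposition \ref{reduction} is Proposition \ref{good}. For (b) we may ignore finitely many groups, and Proposition \ref{lie} covers the groups of Lie type in characteristic $\ell\neq p$.

In characteristic $p$, a block has defect zero or full defect. In the first case $\nu(b)\leq c(n)$, by (a). In the second, the rank of a Sylow $p$-subgroup bounds both the field and the Lie rank, so $|K|$ is bounded.

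For $K=2.A_m$ with $m\geq8$, all automorphisms come from $H=2.S_m$. The defect groups of a block of $H$ are Sylow $p$-subgroups of some $2.S_{pw}$, so bounded rank means bounded defect. Such blocks have finitely many source algebras, by \cite{puig94} and \cite{kessar}, together with \cite{puig01} for the central extension when $p=2$. This bounds $\nu_H$, and we conclude by Lemma \ref{layer}, with $n$ replaced by $2n$.
\end{proof}

\section{Sources of simple modules and simple Mackey functors.}\label{end}
\begin{lemma}\label{rank}
If a block contains a simple module with vertex $Q$, then its rank is bounded in terms of $|Q|$.
\end{lemma}
\begin{proof}
By Kn\"orr's theorem \cite{knorr}, there is a defect group $D\geq Q$ with $C_D(Q)\leq Q$. Let $A$ be a maximal abelian normal subgroup of $D$. The fixed points of the $\mathbb F_pQ$-module $\Omega_1(A)$ lie in $Q$, so $A$ has rank at most $|Q|\log_p|Q|$. The group $D/A$ embeds in $\Aut(A)$, and the $p$-subgroups of $\Aut(A)$ have sectional rank bounded in terms of the rank of $A$ (Lemma 5 of \cite{rose}).
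\end{proof}

For a $kG$-module $U$, let $T_U$ be the subfunctor of the fixed point functor $FP_U$ given by $T_U(H)=t_1^H(U)$. The simple Mackey functors for $G$ are the
\[S_{H,V}=\Ind_{N_G(H)}^G\Inf_{N_G(H)/H}^{N_G(H)}T_V,\]
where $H\leq G$ and $V$ is a simple $kN_G(H)/H$-module \cite{tw}.

\begin{proof}[Proof of Theorem \ref{main}]
Let $S$ be a simple module with vertex $Q$ and source $U$, in a block $b$ of $kG$. The restriction of $S$ to $Q$ is the direct sum of the $jS$, where $j$ runs through a primitive decomposition of $b$ in $(kGb)^Q$. So $U\mid jS$ for some $j$, and $\dim U\leq|j|$. By Lemma \ref{rank} and Theorem \ref{bound}, the dimension of $U$ is bounded in terms of $p$ and $|Q|$. By Dade's theorem \cite{dade} (see the introduction of \cite{dm}), only finitely many $kQ$-modules of bounded dimension are sources of simple modules. This proves (1).

Let $J/H$ be a vertex of $V$, with source $U$. The construction $U\mapsto T_U$ is fully faithful and commutes with induction and restriction. It follows that $S_{H,V}$ has vertex $J$ and source $\Inf_{J/H}^JT_U$ (\S11 of \cite{tw}). A given group $J$ has finitely many normal subgroups $H$, so (2) follows from (1).
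\end{proof}

Theorem \ref{bound} also bounds the position of the $p$-permutation modules in a block, which is the information about $b^\mu$ that the Morita class of $b$ misses. Let $P_{Q,V}$ be the projective cover of $S_{Q,V}$.

\begin{coro}
Let $b$ be a block of $kG$ of rank at most $r$, let $Q$ be a $p$-subgroup of $G$, and put $f=f(p,|Q|,r)$.
\begin{enumerate}
\item The indecomposable summands of the restriction to $Q$ of any simple module in $b$ have dimension at most $f$.
\item If $P_{Q,V}$ lies in $b^\mu$, then the head of the $p$-permutation module $P_{Q,V}(1)$ has length at most $f$. Equivalently, $S_{Q,V}$ occurs at most $f$ times in all as a composition factor of the functors $FP_S$, where $S$ runs through the simple $kG$-modules.
\end{enumerate}
\end{coro}
\begin{proof}
The first assertion was seen in the previous proof. The module $P_{Q,V}(1)$ is an indecomposable summand of $b\,k[G/Q]$ \cite{tw}. So it is a quotient of some $kGj$, whose head has length $|j|\leq f$. Finally, we have $\Hom(P_{Q,V},FP_S)\cong\Hom_{kG}(P_{Q,V}(1),S)$.
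\end{proof}

\begin{re}
The composition length of $P_{Q,V}(1)$ and the decomposition numbers of $b^\mu$, computed in \cite{rog}, admit no such bound. Indeed, the Heisenberg groups over $\mathbb Z/p^a$ have bounded rank and irreducible characters of unbounded degree.
\end{re}

\end{document}
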